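\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_A}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{Heavy particles and Fermi sea}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finitely many classical particles move through a three-dimensional Fermi gas
at zero temperature. The fermions may also have a spatially localized Hartree
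interaction. We prove that in every solution of finite relative energy the
velocities of the particles tend to zero and the field acting on the gas
becomes static. Locally the gas approaches the Fermi sea of this field, up to
the occupation of finitely many bound states. Neither the coupling nor the
initial data are assumed to be small.
\end{abstract}

\section{Introduction}

A heavy particle which travels through a metal loses energy by lifting
electrons out of the Fermi sea. This effect, called electronic stopping or
electronic friction, was estimated by Fermi and Teller \cite{FT} and is a
standard ingredient of molecular dynamics at metals \cite{HT}. In the
underlying model, the Ehrenfest dynamics, the particle obeys Newton's law and
the electrons obey the Schr\"odinger equation in its field. These equations
are reversible and conserve energy. The problem is to prove that they
nevertheless bring the particle to rest.

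Theorems on Hamiltonian friction mostly concern media which respond linearly
to the particle: a wave field \cite{KSK}, vibrating membranes \cite{BdB}, a
continuum of oscillators \cite{Tre}, or a Bose condensate in a mean-field
limit \cite{FGS}. A body in a classical free gas, with initial velocity close
to the final one, is treated in \cite{CMP}. In a two-dimensional Fermi gas of
very high density a tracer moves almost freely for finite times \cite{JMPP}.
We know of no published result on the final motion of a particle in the Fermi
sea, even for weak coupling.

A companion problem concerns the gas itself. Lewin and Sabin \cite{LS1} solved
the Hartree equation for all data of finite energy relative to the Fermi sea
and asked about the behavior for large times. Scattering is known for small
perturbations of homogeneous states \cite{LS2,CdS,BHS}, including the
zero-temperature state \cite{Had}. For an interaction confined to a sample
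between discrete leads, Cornean and Marcelli \cite{CM} proved convergence to a
steady state if the interaction is weak and there are no bound states. They
list the removal of either assumption as an open problem. Bound states do
produce undamped oscillations in the linear case \cite{KSKG}.

We solve the stopping problem for smooth, exponentially decaying potentials,
for any number of particles, any coupling and any initial velocities. The same
theorem shows that a localized Hartree field in the three-dimensional Fermi
sea becomes static, whatever its strength and its bound states. For repulsive,
positive semidefinite interactions this gives return to the ground state. We
do not treat translation invariant Hartree interactions or several reservoirs,
and we obtain no rate of convergence.

For a linear medium the energy bound forbids resonance between the source and
the medium \cite{KSK,Tre}, which is a condition on the Fourier transform of
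the source. The Fermi gas responds nonlinearly. Here the corresponding
condition says that the scattering operator of any limit field commutes with
the Fermi projection. It concerns only transitions into and out of the Fermi
ball, where perturbation theory is not available. We use causality and
Holmgren's theorem to carry it to all momenta. At large momenta the Born
approximation is valid and shows that the field is static.

Let us write down the equations. In $L^2=L^2(\R^3)$ put
$$
  p=-i\nabla,\qquad H_0=-\Delta,\qquad
  \Pi_R=\one(|p|<R),\qquad \Pi_R^\perp=1-\Pi_R .
$$
We choose units in which the Fermi sea is $\Pi=\Pi_1$. A {\it state} of the
gas is an operator $0\le\gamma\le1$, and $\rho(x)=\gamma(x,x)$ is its density.
The particles have positions $X=(X_1,\dots,X_N)$, masses $m_j$ and charges
$Z_j$. The case $N=0$ is allowed. The system is
\begin{align}
\label{gas}
  i\dot\gamma&=[H_0+V,\gamma],\\
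\label{field}
  V(t,x)&=\sum_{j=1}^N Z_j\,v(x-X_j(t))+v_0(x)+\int w(x,y)\rho(t,y)\,dy,\\
\label{newton}
  m_j\ddot X_j&=-\nabla_{X_j}G(X)+Z_j\int\nabla v(x-X_j)\,\rho(t,x)\,dx .
\end{align}
Here $v$ is the potential of a particle and $v_0$ that of a fixed impurity.
The function $G$ is the potential energy of the particles, mutual and
external. A typical interaction is $w(x,y)=\theta(x)w_0(x-y)\theta(y)$ with a
cutoff $\theta$ of arbitrary size.

As in \cite{FLLS,LS1}, the kinetic energy of a state relative to $\Pi$ is the
monotone limit $T(\gamma)=\lim_{n\to\infty}T_n(\gamma)\in[0,\infty]$, where
\begin{equation}
\label{T}
  T_n(\gamma)=\Tr K_n^{1/2}
     \big(\Pi^\perp\gamma\Pi^\perp+\Pi(1-\gamma)\Pi\big)K_n^{1/2},
  \qquad K_n=|H_0-1|\,\Pi_n .
\end{equation}
The energy of the system equals
\begin{multline}
\label{energy}
  E=\sum_j\frac{m_j}{2}|\dot X_j|^2+G(X)+T(\gamma)\\
   +\int\Big(v_0(x)+\sum_j Z_jv(x-X_j)\Big)\rho(x)\,dx
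   +\frac12\iint w(x,y)\rho(x)\rho(y)\,dx\,dy .
\end{multline}

In Section \ref{sec:tech} we list the hypotheses and state three technical
theorems. Theorem \ref{theo:exist} gives a global solution. Theorem
\ref{theo:limit} says that the limits of its translates excite no fermions.
Theorem \ref{theo:rigid}, a linear statement and the central point of the
paper, says that a field which excites no fermions is static, provided that
its centers have a common mean velocity.

The main results, Theorems \ref{theo:main} and \ref{theo:repulsive}, are
deduced from these in Section \ref{sec:final}. There we first show, by an
ergodic argument, that the mean velocities exist and vanish.

Theorems \ref{theo:exist} and \ref{theo:limit} are proved in Sections
\ref{sec:exist} and \ref{sec:limit}. In Section \ref{sec:support} we describe
the support of the scattering kernel, and in Section \ref{sec:rigid} we use it
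to prove Theorem \ref{theo:rigid}. The results which we quote from microlocal
analysis and spectral theory are stated in Section \ref{sec:quoted}.

\section{Technical theorems}
\label{sec:tech}

The functions $v,v_0,w,G$ are real and of class $C^2$. We fix $\alpha>0$ and
make four assumptions.
\medskip

{\bf H1}. {\it The functions $v,v_0$ and their derivatives up to order two are
$O(e^{-\alpha|x|})$, and $v\not\equiv0$.}
\smallskip

{\bf H2}. {\it The kernel $w$ is symmetric. It and its derivatives up to order
two are $O(e^{-\alpha|x|-\alpha|y|})$. Moreover,
$\iint w(x,y)\rho(x)\rho(y)\,dx\,dy\ge0$ for $0\le\rho\in L^1+L^\infty$.}
\smallskip

{\bf H3}. {\it $m_j>0$, $Z_j>0$, $G\ge0$, and $\nabla G$ is bounded on each
set $\{G\le c\}$.}
\smallskip

{\bf H4}. {\it The initial state $\gamma_0$ satisfies $T(\gamma_0)<\infty$.}
\medskip

The potentials $v,v_0$ may have any sign, and $X(0),\dot X(0)$ are arbitrary.
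The simplest example is one particle shot into the unperturbed sea: $N=1$,
$v_0=w=G=0$, $\gamma_0=\Pi$.

A real Lipschitz function $V$ on $\R\times\R^3$ is called a {\it localized
field} if
\begin{equation}
\label{localized}
  |V(t,x)|\le C\sum_{j\in J}e^{-\alpha|x-Y_j(t)|}
\end{equation}
for a finite family of Lipschitz curves $Y_j:\R\to\R^3$, its {\it centers}.

\begin{theo}
\label{theo:exist}
Under {\bf H1}--{\bf H4} the system (\ref{gas})--(\ref{newton}) has a unique
solution on the whole time axis, in the sense of Section \ref{sec:local}. The
energy $E$ is conserved, and $T(\gamma(t))$, $\dot X$, $\ddot X$ are bounded.
The function $V$ is a localized field with centers $X_0\equiv0$,
$X_1,\dots,X_N$.
\end{theo}

For a localized field $V$ let $U(t,s)$ be the unitary propagator of
$H_0+V(t)$, and put $W(t)=U(0,t)e^{-itH_0}$. Then
\begin{equation}
\label{duhamel}
  W(t)f-W(s)f=i\int_s^t U(0,r)V(r)e^{-irH_0}f\,dr .
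\end{equation}
The norm $\|V(r)\|_{L^2}$ is bounded and
$\|e^{-irH_0}f\|_{L^\infty}\le|r|^{-3/2}\|f\|_{L^1}$. This gives Cook's
estimate
\begin{equation}
\label{cook}
  \|W(t)f-W(s)f\|\le C|s|^{-1/2}\|f\|_{L^1}\qquad\mbox{for } t/s\ge1 .
\end{equation}
So the strong limits $\Omega_\pm=W(\pm\infty)$ exist and are isometries. The
{\it scattering operator} is $S=\Omega_+^*\Omega_-$. We do not need it to be
unitary.

Take a solution from Theorem \ref{theo:exist} and any sequences
$t_n\to+\infty$, $a_n\in\R^3$. Put $(\tau_nf)(x)=f(x-a_n)$ and
$$
  V_n(t,x)=V(t_n+t,a_n+x),\qquad
  \gamma_n(t)=\tau_n^{-1}\gamma(t_n+t)\tau_n .
$$
By compactness, along a subsequence we have the following.

(i) For $j$ in some set $J\subset\{0,\dots,N\}$ the curves $X_j(t_n+t)-a_n$
converge locally uniformly to curves $Y_j(t)$. For the other $j$,
$|X_j(t_n)-a_n|\to\infty$.

(ii) $V_n$ converges locally uniformly to a localized field $V_*$ with centers
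$Y_j$, $j\in J$.

(iii) $\gamma_n(0)$ converges to a state $\gamma_*$ in the weak operator
topology.
\smallskip

We call $(Y,V_*,\gamma_*)$ a {\it limit solution}. Let $U_*$ be the propagator
of $H_0+V_*$. We write
$$
  \gamma_*(t)=U_*(t,0)\gamma_*U_*(0,t),\qquad
  \mu_t=\sum_{j\in J\setminus\{0\}}Z_j\,\delta_{Y_j(t)} .
$$

\begin{theo}
\label{theo:limit}
Under {\bf H1}--{\bf H4} every limit solution has the following properties.

(1) For each $t$ the states $\gamma_n(t)$ converge weakly to $\gamma_*(t)$,
and their densities satisfy $\int\chi\rho_n(t)\to\int\chi\rho_*(t)$ for
$\chi\in L^1\cap L^\infty$. Moreover,
\begin{equation}
\label{limitfield}
  V_*(t,x)=(v*\mu_t)(x)+v_0(x-Y_0)+\int w(x-Y_0,y-Y_0)\rho_*(t,y)\,dy,
\end{equation}
where the last two terms are absent if $0\notin J$.

(2) The operators $\Omega_\pm,S$ of the field $V_*$ satisfy
$\gamma_*\Omega_\pm=\Omega_\pm\Pi$ and $S\Pi=\Pi S$.
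\end{theo}

\begin{theo}
\label{theo:rigid}
Let $V$ be a localized field whose centers satisfy $Y_j(t)=ut+o(|t|)$ as
$t\to\pm\infty$, with the same $u\in\R^3$ for all $j$. If $S\Pi=\Pi S$, then
$V$ does not depend on $t$. If in addition $u\ne0$, then $V=0$.
\end{theo}

{\bf Comments}. The identity $S\Pi=\Pi S$ means that no fermion crosses the
Fermi surface. A limit field is reproduced by the solution infinitely many
times, so a positive amount of excitation at each occurrence would cost
infinite energy.

Theorem \ref{theo:rigid} depends on the dimension. On the line the potential
$-2\cosh^{-2}(x-ut)$ is reflectionless. Its scattering operator is a function
of $p$ and commutes with $\Pi$ for every $u$.

\section{Final dynamics}
\label{sec:final}

By {\bf H1} the Fourier transform of $v$ is real analytic and not identically
zero. Hence convolution with $v$ is injective on finite measures. We use this
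twice below.

\subsection{Mean velocities}

\begin{prop}
\label{prop:mean}
In every limit solution $Y_j(t)=o(|t|)$ as $t\to\pm\infty$ for all $j\in J$.
\end{prop}

{\it Proof}. The curve $Y_0$, if present, is constant. Fix $j\ge1$. Consider
the curves $\R\to\R^3$ with Lipschitz constant at most $\sup|\dot X|$, with
the topology of locally uniform convergence. Add a point $\infty$, to which a
sequence of curves converges if their values at $t=0$ tend to infinity. We
obtain a compact metrizable space.

Let $\Gamma$ be the set of all limits $Y=(Y_0,\dots,Y_N)$ of the families
$$
  \big(X_i(t_n+\cdot)-X_j(t_n)\big)_{i=0}^N,\qquad t_n\to+\infty .
$$
It is compact, and each $Y\in\Gamma$ is the family of centers of some limit
solution. The map
$$
  (\sigma Y)_i(t)=Y_i(t+1)-Y_j(1),
$$
which leaves the components equal to $\infty$ unchanged, is a homeomorphism of
$\Gamma$. For the continuous function $\varphi(Y)=Y_j(1)$ we have
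\begin{equation}
\label{birkhoff}
  Y_j(n)=\sum_{k=0}^{n-1}\varphi(\sigma^kY),\qquad
  Y_j(-n)=-\sum_{k=1}^{n}\varphi(\sigma^{-k}Y).
\end{equation}

Let $\nu$ be an ergodic invariant probability measure on $\Gamma$, and let
$u=\int\varphi\,d\nu$. The set $J=\{i:Y_i\ne\infty\}$ contains $j$ and is the
same for almost all $Y$. We apply Birkhoff's theorem, for $\sigma$ and
$\sigma^{-1}$, to the bounded functions $Y_i(1)-Y_i(0)$, $i\in J$. Almost
surely $Y_i(t)/t\to u_i$ as $t\to\pm\infty$, where the $u_i$ are constants and
$u_j=u$. By Poincar\'e's recurrence theorem, almost surely
$Y_i(n)-Y_j(n)=(\sigma^nY)_i(0)$ is bounded along a sequence $n\to\infty$.
Therefore $u_i=u$ for all $i\in J$.

Suppose that $u\ne0$, and take a limit solution with such centers $Y$. Then
$0\notin J$, so $V_*=v*\mu_t$ by (\ref{limitfield}). This is not zero, since
$\mu_t$ is a nonzero positive measure. But Theorems \ref{theo:limit} and
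\ref{theo:rigid} give $V_*=0$.

Thus $\int\varphi\,d\nu=0$ for all ergodic measures, and hence for all
invariant ones. Any limit of empirical measures along a forward or backward
orbit is invariant. So (\ref{birkhoff}) gives $Y_j(t)=o(|t|)$ for {\it every}
$Y\in\Gamma$. Finally, if a limit solution has $j\in J$, then its centers,
shifted by $-Y_j(0)$, form an element of $\Gamma$. \qed

\subsection{General case}

\begin{theo}
\label{theo:main}
Under {\bf H1}--{\bf H4} every solution of (\ref{gas})--(\ref{newton}) has the
following properties.

(1) $\dot X_j(t)\to0$ as $t\to+\infty$, for all $j$.

(2) $\sup_x|V(t+s,x)-V(t,x)|\to0$ as $t\to+\infty$, for every $s$.

(3) In every limit solution the centers $Y_j$ and the field $V_*$ are
independent of time. With $H_*=H_0+V_*$,
\begin{equation}
\label{finalstate}
  \gamma_*(t)=\one_{(0,1)}(H_*)+e^{-itH_*}\gamma_b\,e^{itH_*},
\end{equation}
where $\gamma_b$ is a state supported in the finite-dimensional span of the
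eigenfunctions of $H_*$.
\end{theo}

By time reversal the same holds as $t\to-\infty$.
\smallskip

{\it Proof}. Take any limit solution. By Proposition \ref{prop:mean} and
Theorems \ref{theo:limit} and \ref{theo:rigid}, the field $V_*$ is static. By
(\ref{localized}) it decays exponentially, so assertion {\bf 2}(a) of Section
\ref{sec:quoted} applies to $H_*$. We have
$$
  \gamma_*\Omega_+=\Omega_+\Pi=\one_{(0,1)}(H_*)\,\Omega_+ .
$$
Thus $\gamma_*$ preserves the range of $\Omega_+$ and equals
$\one_{(0,1)}(H_*)$ there. Being self-adjoint, it also preserves the
orthogonal complement, which is spanned by finitely many eigenfunctions
$\psi_k$. This proves (\ref{finalstate}).

It follows that $\rho_*(t)-\rho_*(0)$ lies in the span of the products
$\psi_k\overline{\psi_l}$. Since $V_*$ is static, (\ref{limitfield}) shows
that the functions $v*\mu_t$, $t\in\R$, span a finite-dimensional space. Then
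so do the measures $\mu_t$. Choosing a basis among them, we see that all
$\mu_t$ are supported in one finite set. The charges are positive, so
$Y_j(t)\in\supp\mu_t$ for $j\in J\setminus\{0\}$. By continuity $Y_j$ is
constant, and (3) is proved.

If (2) failed along some $(t_n,a_n)$, we would get a limit field depending on
time. To prove (1), take $a_n=X_j(t_n)$ in (3). We obtain
$X_j(t+s)-X_j(t)\to0$ for every $s>0$. Since $\ddot X$ is bounded,
$$
  |\dot X_j(t)|\le s^{-1}|X_j(t+s)-X_j(t)|+Cs .
$$
Now let $t\to+\infty$ and then $s\to0$. \qed

\begin{rem}
The last term in (\ref{finalstate}) can depend on time. If $N=0$ and $w=0$, a
nonzero matrix element of $\gamma(t)$ between bound states of different
energies oscillates forever. The theorem says that such oscillations can
survive only if they affect neither the field nor the motion of the particles.
\end{rem}

\subsection{Repulsive case}

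\begin{theo}
\label{theo:repulsive}
Assume {\bf H1}--{\bf H4}, and let $v,v_0,w$ be non-negative functions. Then
$\gamma_*=\one_{(-\infty,1)}(H_*)$ in every limit solution. In particular:

(a) If $N=1$ and $v_0=w=0$, then $\gamma(t)$, translated by $-X_1(t)$,
converges weakly to $\one_{(-\infty,1)}(H_0+Z_1v)$.

(b) If $N=0$ and the kernel $w$ is also positive semidefinite, then
$\gamma(t)$ converges weakly to a state $\gamma_\infty$ which is independent
of $\gamma_0$ and satisfies
$$
  \gamma_\infty=\one_{(-\infty,1)}
  \Big(H_0+v_0+\int w(\cdot,y)\rho_\infty(y)\,dy\Big).
$$
\end{theo}

{\it Proof}. We have $V_*\ge0$, and positive eigenvalues do not occur. So
$H_*$ has no eigenvalues. This gives the first assertion and (a).

For (b) take two limit solutions with $a_n=0$, possibly coming from different
initial states. Write their states as $P_i=\one_{(-\infty,1)}(H_i)$, with
densities $\rho_i$, $i=1,2$. It suffices to show that the function
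$D=H_1-H_2=\int w(\cdot,y)(\rho_1-\rho_2)(y)\,dy$ vanishes. By {\bf 2}(b) of
Section \ref{sec:quoted}, the operators $DP_i$ are trace class. Put
$$
  P=P_1(1-P_2),\qquad L_1=(1-H_1)P_1\ge0,\qquad L_2=(H_2-1)(1-P_2)\ge0 .
$$
Then $B:=P_1D(1-P_2)=-L_1P-PL_2$ on the domain of $H_2$. Therefore
$$
  \Tr De^{-sL_1}Pe^{-sL_2}-\Tr DP
  =\int_0^s\big\|e^{-rL_1/2}Be^{-rL_2/2}\big\|_\HS^2\,dr\ge0 ,
$$
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. As $s\to\infty$ the first
trace tends to zero, because $P_1e^{-sL_1}\to0$ strongly. Hence
$\Tr DP_1(1-P_2)\le0$. Exchanging the indices and taking the adjoint, we get
$\Tr D(1-P_1)P_2\ge0$. The difference of these two inequalities reads
$$
  \iint w(x,y)(\rho_1-\rho_2)(x)(\rho_1-\rho_2)(y)\,dx\,dy
  =\Tr D(P_1-P_2)\le0 .
$$
The Cauchy--Schwarz inequality for the form $w$ now gives $D=0$. \qed

\section{Proof of Theorem \ref{theo:exist}}
\label{sec:exist}

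\subsection{Estimates of the density}

Write $\jp=(1+H_0)^{1/2}$. Let $\BB$ be the Banach space of bounded operators
$A$ on $L^2$ with finite norm
$$
  \|A\|_\BB=\|A\|+\|\jp\Pi_2^\perp A\|_\HS ,
$$
and let $\YY=H^1\cap W^{1,\infty}$. For an orthonormal basis $\{e_k\}$ put
$$
  \phi_k=Ae_k,\qquad \rho=\sum_k|\phi_k|^2,\qquad
  q=2\sum_k\im\overline{\phi_k}\,\nabla\phi_k .
$$
These are the density and the current of $\gamma=AA^*$. For bounded $\chi\ge0$
we have $\int\chi\rho=\|\chi^{1/2}A\|_\HS^2=\Tr\chi^{1/2}\gamma\chi^{1/2}$, so
$\rho$ depends only on $\gamma$.

\begin{lem}
\label{lem:density}
(a) The norm of $\sum_k(|\phi_k|^2+|\nabla\phi_k|^2)$ in $L^1+L^\infty$ is at
most $C\|A\|_\BB^2$.

(b) $\|VA\|_\BB\le2\|\jp VA\|_\HS\le C\|V\|_\YY\|A\|_\BB$.

(c) If $\gamma=AA^*$ is a state with $T=T(\gamma)<\infty$, then
$\|A\|_\BB\le1+\sqrt{2T}$. For $R\ge2$,
\begin{equation}
\label{high}
  \|\Pi_R^\perp A\|_\HS^2\le\frac{T}{R^2-1},\qquad
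  \Big|\int\chi\rho\Big|\le CR^3\|\chi\|_{L^1}
     +\frac{2T}{R^2-1}\|\chi\|_{L^\infty}.
\end{equation}
\end{lem}

{\it Proof}. The functionals $f\mapsto(\Pi_Rf)(x)$ and
$f\mapsto(\nabla\Pi_Rf)(x)$ on $L^2$ have norms $O(R^{3/2})$ and $O(R^{5/2})$.
By Parseval's identity,
$$
  \sum_k|\Pi_R\phi_k(x)|^2\le CR^3\|A\|^2,\qquad
  \sum_k|\nabla\Pi_R\phi_k(x)|^2\le CR^5\|A\|^2 .
$$
The splitting $\phi_k=\Pi_2\phi_k+\Pi_2^\perp\phi_k$ gives (a). Assertion (b)
follows from (a), since $\|\jp VA\|_\HS^2=\sum_k\|V\phi_k\|_{H^1}^2$. By
(\ref{T}), $\|(H_0-1)^{1/2}\Pi^\perp A\|_\HS^2\le T$. This gives the first two
bounds in (c), and the splitting at $|p|=R$ gives the last one. \qed

\subsection{Local solutions}
\label{sec:local}

By a solution we mean a pair $X\in C^2$, $\gamma=AA^*$, where $A(t)$ is
continuous in $\BB$, equations (\ref{field}) and (\ref{newton}) hold, and
\begin{equation}
\label{mild}
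  A(t)=e^{-itH_0}\gamma_0^{1/2}-i\int_0^te^{-i(t-s)H_0}V(s)A(s)\,ds .
\end{equation}
Then $A(t)=U(t,0)\gamma_0^{1/2}$, so $\gamma(t)=U(t,0)\gamma_0U(0,t)$ is a
state and solves (\ref{gas}).

Left multiplication by $e^{-itH_0}$ is a strongly continuous group of
isometries of $\BB$. By Lemma \ref{lem:density}(a) and the Cauchy--Schwarz
inequality, $\rho$ and $q$ are locally Lipschitz functions of $A\in\BB$ with
values in $L^1+L^\infty$. By {\bf H1}--{\bf H3} the field $V\in\YY$ and the
forces in (\ref{newton}) are Lipschitz on bounded sets of $(A,X)$. By Lemma
\ref{lem:density}(b) so is $VA\in\BB$. The contraction principle gives a
unique local solution, which can be continued as long as $(A,X,\dot X)$ stays
bounded.

\subsection{Conservation of energy}

Each $\phi_k(t)$ is an $H^1$ solution of the Schr\"odinger equation. Summing
the continuity equations, we get $\partial_t\rho+\operatorname{div}q=0$. We
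claim that
\begin{equation}
\label{work}
  T(\gamma(t))-T(\gamma_0)=-\int_0^t\!\!\int\nabla V\cdot q\,dx\,ds .
\end{equation}
Indeed,
$$
  \Pi_n\big(e^{itH_0}\gamma(t)e^{-itH_0}-\gamma_0\big)\Pi_n
  =-i\int_0^te^{isH_0}\Pi_n[V,\gamma]\Pi_ne^{-isH_0}\,ds .
$$
The integrand is locally bounded in the trace norm, because $\Pi_n|V|^{1/2}$
and $|V|^{1/2}A$ are Hilbert--Schmidt. Multiply by $(H_0-1)\Pi_n$ and take the
trace. With scalar products antilinear in the first argument, we obtain
$$
  T_n(\gamma(t))-T_n(\gamma_0)
  =2\im\int_0^t\sum_k\big\langle(H_0-1)\Pi_n\phi_k,V\phi_k\big\rangle\,ds .
$$
For $n\ge2$, removing $\Pi_n$ changes the sum by at most
$\|\jp\Pi_n^\perp A\|_\HS\,\|\jp VA\|_\HS$. This is locally bounded in $s$ and
tends to zero as $n\to\infty$. Finally,
$$
  \im\langle(H_0-1)\phi_k,V\phi_k\rangle
  =-\int\nabla V\cdot\im\overline{\phi_k}\,\nabla\phi_k\,dx ,
$$
which proves (\ref{work}).

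By the continuity equation, the derivative of the second line of
(\ref{energy}) equals
$$
  \int\nabla V\cdot q\,dx-\sum_jZ_j\dot X_j\cdot\int\nabla v(x-X_j)\rho\,dx .
$$
Together with (\ref{work}) and (\ref{newton}) this gives $\dot E=0$.

By (\ref{high}) with $R$ large, the term of (\ref{energy}) linear in $\rho$ is
at least $-C-T/2$. The other terms are non-negative. Hence $T$, $\dot X$ and
$G(X)$ are bounded. Then $\|A\|_\BB$ is bounded and the solution is global.
Moreover, $\rho$ and $q$ are bounded in $L^1+L^\infty$. This gives the bound
on $\ddot X$, the estimate (\ref{localized}) and the bound on $\nabla V$. The
derivative $\partial_tV$ is bounded as well, since
$\partial_t\int w\rho\,dy=\int\nabla_yw\cdot q\,dy$. \qed

\section{Proof of Theorem \ref{theo:limit}}
\label{sec:limit}

Let $U_n,W_n$ correspond to $V_n$, and let $W_*,\Omega_\pm$ correspond to
$V_*$.
\medskip

{\bf 1}. The fields $V_n$ are uniformly bounded and converge pointwise. By
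Duhamel's formula, $U_n(t,s)\to U_*(t,s)$ strongly. Therefore
$\gamma_n(t)\to\gamma_*(t)$ weakly. The functional $T$ is translation
invariant and weakly lower semicontinuous, so it is bounded on all these
states by one constant.

For any such state and $0\le\chi\in L^1\cap L^\infty$, (\ref{high}) gives
$$
  \Big|\Big(\int\chi\rho\Big)^{1/2}
      -\big(\Tr\gamma\,\Pi_R\chi\Pi_R\big)^{1/2}\Big|
  \le C\|\chi\|_{L^\infty}^{1/2}R^{-1}.
$$
The operator $\Pi_R\chi\Pi_R$ is trace class, so the trace passes to the weak
limit. Letting $R\to\infty$, we get the convergence of the densities. Passing
to the limit in (\ref{field}), we obtain (\ref{limitfield}). Assertion (1) is
proved.
\medskip

{\bf 2}. Let $f$ have Fourier transform $\hat f\in C_0^\infty(\{|p|\ne1\})$.
Such functions are dense in $L^2$, and $\Pi f$ is again of this type. Let
$h=\one(p\in\supp\hat f)$. For any state
$\gamma-\Pi=\gamma\Pi^\perp-(1-\gamma)\Pi$, $\gamma^2\le\gamma$ and
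$(1-\gamma)^2\le1-\gamma$. Since $|H_0-1|$ is bounded away from zero on the
range of $h$, it follows that
$$
  \|(\gamma-\Pi)h\|_\HS^2\le C_h\,T(\gamma).
$$
For the original solution put
$$
  Q(t)=\gamma_0W(t)-W(t)\Pi=U(0,t)\big(\gamma(t)-\Pi\big)e^{-itH_0}.
$$
By Theorem \ref{theo:exist}, $\|Q(t)h\|_\HS$ is bounded. The strong limit
$Q(+\infty)h$ exists and is Hilbert--Schmidt by Fatou's lemma. In particular,
$Q(0)h$ and $Q(+\infty)h$ are compact.

The functions $f_n=\tau_ne^{it_nH_0}f$ satisfy $hf_n=f_n$. They tend weakly to
zero, because $\|f_n\|=\|f\|$ and $\|f_n\|_{L^\infty}\to0$. Hence
\begin{equation}
\label{compact}
  \|Q(0)f_n\|\to0,\qquad \|Q(+\infty)f_n\|\to0 .
\end{equation}

{\bf 3}. From the definitions,
$W_n(s)f=\tau_n^{-1}U(t_n,0)W(t_n+s)f_n$. Therefore
$$
  \gamma_n(0)W_n(s)f-W_n(s)\Pi f=\tau_n^{-1}U(t_n,0)\,Q(t_n+s)f_n .
$$
Take $s=-t_n$ and $s=+\infty$. In both cases the right-hand side tends to zero
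by (\ref{compact}).

For fixed $s$ we have $W_n(s)\to W_*(s)$ strongly, and (\ref{cook}) holds
uniformly in $n$. So $W_n(-t_n)\to\Omega_-$ and $W_n(+\infty)\to\Omega_+$
strongly. Passing to the weak limit, we get
$\gamma_*\Omega_\pm f=\Omega_\pm\Pi f$. By density
$\gamma_*\Omega_\pm=\Omega_\pm\Pi$, and then
$S\Pi=\Omega_+^*\gamma_*\Omega_-=\Pi S$. \qed

\section{Support of the scattering kernel}
\label{sec:support}

In this section $V$ is a localized field whose centers are $o(|t|)$ as
$t\to\pm\infty$. Let $\KK(p',p)$ be the kernel of $S-1$ in momentum space.
This is the tempered distribution on $\R^6$ defined by
$$
  \KK\big(\overline{\hat g}\otimes\hat f\big)=\langle g,(S-1)f\rangle ,
$$
where the Fourier transform is unitary. Put
$$
  M=\{(p',p):p'\ne0,\ p\ne0\},\qquad \omega(p',p)=|p'|^2-|p|^2 .
$$
We call the sets $\Sigma_c=\{\omega=c\}\cap M$, $c\in\R$, the {\it shells}.

\begin{prop}
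\label{prop:shells}
The set $F=M\cap\supp\KK$ is a union of shells.
\end{prop}

The proof rests on the next lemma, in which $\WF$ is the analytic wave front
set (Section \ref{sec:quoted}). It says that a fermion cannot leave the field
before it has arrived. The derivation of analyticity from this property is due
to Iagolnitzer and Stapp \cite{IS}, who introduced it in $S$-matrix theory.

\begin{lem}
\label{lem:causal}
If $(p',p)\in M$ and $(p',p;\zeta)\in\WF(\KK)$, then $\zeta=(2s'p',-2sp)$ for
some real $s\le s'$.
\end{lem}

{\it Proof}. Write $\zeta=(-y',y)$. For $L\ge1$ define wave packets $f,g$ by
$$
  \hat f(\xi)=e^{-L|\xi-p|^2/2-iLy\cdot\xi},\qquad
  \hat g(\xi)=e^{-L|\xi-p'|^2/2-iLy'\cdot\xi}.
$$
Their $L^2$ norms are bounded. The quantity in the definition (\ref{fbi}) of
$\WF(\KK)$ is exactly $\langle g,(S-1)f\rangle$. A Gaussian integration gives
\begin{equation}
\label{gauss}
  |e^{-itH_0}f(x)|=|L+2it|^{-3/2}
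     \exp\Big(-\frac{L\,|x-Ly-2tp|^2}{2(L^2+4t^2)}\Big).
\end{equation}

Let $s$ be the solution of $y+2sp=0$, or $s=+\infty$ if there is none. Let
$s'$ be the solution of $y'+2s'p'=0$, or $s'=-\infty$ if there is none. If
$s\le s'$, both are finite and $\zeta$ has the stated form. Suppose that
$s>s'$, and choose a real $r\in(s',s)$.

Since $p\ne0$, there is $\delta>0$ such that
$$
  |y+2\lambda p|\ge4\delta(1+|\lambda|)\qquad\mbox{for all }\lambda\le r .
$$
After decreasing $\delta$, this inequality holds in a neighborhood of $(p,y)$.
Put $\ell=L+|t|$. For large $L$, all centers satisfy $|Y_j(t)|\le\delta\ell$
for all $t$.

Let $t\le Lr$. Then $|Ly+2tp|\ge4\delta\ell$. In the ball $|x|\le2\delta\ell$
the function (\ref{gauss}) is at most $C\ell^{-3/2}e^{-\delta^2L/2}$. Outside
this ball $|V|\le Ce^{-\alpha\delta\ell}$. Therefore
$$
  \|V(t)e^{-itH_0}f\|\le C\ell^{-3/2}e^{-\delta^2L/2}+Ce^{-\alpha\delta\ell},
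  \qquad t\le Lr .
$$
The same argument applies to $g$ for $t\ge Lr$. By (\ref{duhamel}), for some
$c>0$,
$$
  \|\Omega_-f-W(Lr)f\|+\|\Omega_+g-W(Lr)g\|\le Ce^{-cL}.
$$
The operator $W(Lr)$ is unitary, so
$$
  \langle g,Sf\rangle=\langle\Omega_+g,\Omega_-f\rangle
  =\langle g,f\rangle+O(e^{-cL}).
$$
This is uniform in a neighborhood of $(p',p,y',y)$. Hence
$(p',p;\zeta)\notin\WF(\KK)$. \qed

{\it Proof of Proposition \ref{prop:shells}}. Let $\zeta$ be an exterior
normal to $F$ at $(p',p)$. By Holmgren's theorem, assertion {\bf 1}(b) of
Section \ref{sec:quoted}, both $\zeta$ and $-\zeta$ belong to $\WF(\KK)$ at
this point. Lemma \ref{lem:causal} gives $\zeta=(2s'p',-2sp)$ with $s\le s'$
and $-s\le-s'$. Thus $\zeta=s\,d\omega$.

Since $d\omega\ne0$ on $M$, near any point of $M$ we can take $\omega$ as one
of six coordinates. The other five coordinate vector fields are annihilated by
all exterior normals to $F$. By Bony's theorem {\bf 1}(c), their flows
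preserve $F$. So $F\cap\Sigma_c$ is open in $\Sigma_c$. It is also closed, and
$\Sigma_c$ is connected, being diffeomorphic to
$\mathbb S^2\times\mathbb S^2\times(0,\infty)$. \qed

\section{Proof of Theorem \ref{theo:rigid}}
\label{sec:rigid}

The next lemma is a version of the high-velocity formula of Enss and Weder
\cite{EW}. We give the proof because our fields move.

\begin{lem}
\label{lem:fast}
A localized field is determined by its scattering operator.
\end{lem}

{\it Proof}. Put $I(f)=\int_\R\|V(t)e^{-itH_0}f\|\,dt$. By (\ref{duhamel}),
$$
  \|U(t,0)\Omega_-f-e^{-itH_0}f\|\le I(f).
$$
We use this in the identity $S-1=(\Omega_+-\Omega_-)^*\Omega_-$, with
$\Omega_+-\Omega_-$ given by (\ref{duhamel}). The result is
\begin{equation}
\label{born}
  \Big|\,i\langle g,(S-1)f\rangle
     -\int_\R\langle e^{-itH_0}g,V(t)e^{-itH_0}f\rangle\,dt\Big|\le I(f)I(g).
\end{equation}

Let $\hat f,\hat g\in C_0^\infty$, and let $\eta$ be a unit vector. Put
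$f_k=e^{ik\eta\cdot x}f$ and $g_k=e^{ik\eta\cdot x}g$. Then
$$
  (e^{-itH_0}f_k)(x)=e^{ik\eta\cdot x-ik^2t}\,(e^{-itH_0}f)(x-2kt\eta).
$$
Take $k$ large compared with $\supp\hat f$ and with the Lipschitz constants of
the centers. For $|x|\le k|t|$ we have
$|V(t,x+2kt\eta)|\le Ce^{-\alpha k|t|/2}$. For $|x|\ge k|t|$, integration by
parts in the Fourier integral gives $|e^{-itH_0}f(x)|\le C(1+|x|)^{-2}$. Since
$\|V(t)\|_{L^2}$ is bounded,
\begin{equation}
\label{fastbound}
  \|V(t)e^{-itH_0}f_k\|\le C(1+k|t|)^{-2}.
\end{equation}
In particular, $I(f_k)I(g_k)=O(k^{-2})$.

Apply (\ref{born}) to $f_k,g_k$ and substitute $l=2kt$. By (\ref{fastbound})
and dominated convergence,
$$
  \lim_{k\to\infty}2ik\,\langle g_k,(S-1)f_k\rangle
  =\int\overline{g(x)}f(x)\int_\R V(0,x+l\eta)\,dl\,dx .
$$
So $S$ determines the integrals of $V(0,\cdot)$ over all lines. These
determine its Fourier transform on every plane $\eta^\perp$, and hence
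$V(0,\cdot)$ itself. Finally, the field $V(s+t,x)$ has wave operators
$U(s,0)\Omega_\pm e^{isH_0}$. Its scattering operator is
\begin{equation}
\label{shift}
  e^{-isH_0}Se^{isH_0},
\end{equation}
so $S$ determines $V(s,\cdot)$ for every $s$. \qed

We now prove Theorem \ref{theo:rigid}.
\medskip

{\bf 1}. Put $b=u/2$ and $V^b(t,x)=V(t,x+2bt)$. This is a localized field with
centers $o(|t|)$. The Galilean transformation
$$
  \psi(t,x)\mapsto e^{-ib\cdot x-i|b|^2t}\,\psi(t,x+2bt)
$$
shows that its scattering operator is $S^b=e^{-ib\cdot x}Se^{ib\cdot x}$. By
assumption, $S^b$ commutes with $\one(|p+b|<1)$. Let $F$ be the set from
Proposition \ref{prop:shells} for $V^b$. It contains no pair $(p',p)$ in which
one momentum lies strictly inside the ball $|p+b|<1$ and the other strictly
outside.
\medskip

{\bf 2}. Every shell $\Sigma_c$ with $c\ne0$ contains such a pair. Indeed, let
$c>0$. The supremum of $|p|$ over the ball is $1+|b|$. Choose $p\ne0$ inside
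the ball with $|p|^2+c>(1+|b|)^2$. Then any $p'$ with $|p'|^2=|p|^2+c$ lies
strictly outside. For $c<0$ exchange $p$ and $p'$. By Proposition
\ref{prop:shells}, $F\subset\Sigma_0$.
\medskip

{\bf 3}. Let $u=0$ and $a>0$. Since $F\subset\Sigma_0$, we have
$\langle g,Sf\rangle=\langle f,Sg\rangle=0$ whenever
$\hat f\in C_0^\infty(\{0<|p|<a\})$ and $\hat g\in C_0^\infty(\{|p|>a\})$. By
density $S$ commutes with every $\Pi_a$, and hence with $e^{isH_0}$. By
(\ref{shift}), all time translates of $V$ have the same scattering operator.
By Lemma \ref{lem:fast} they coincide.
\medskip

{\bf 4}. Let $u\ne0$. Choose $r$ with $\max(1,|b|)<r<1+|b|$, and put
$p=-rb/|b|$, $p'=-p$. Then $(p',p)\in\Sigma_0$ and $|p+b|<1<|p'+b|$. So $F$ is
empty. Functions with $\hat f\in C_0^\infty(\R^3\setminus\{0\})$ are dense,
and therefore $S^b=1$. This is the scattering operator of the zero field. By
Lemma \ref{lem:fast}, $V^b=0$. \qed

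\section{Wave front sets and Schr\"odinger operators}
\label{sec:quoted}

\noindent
{\bf 1}. (a) Let $\KK$ be a tempered distribution on $\R^d$. A point
$(z_0;\zeta_0)$ with $\zeta_0\ne0$ lies outside the analytic wave front set
$\WF(\KK)$ if and only if there are $C,c>0$ such that
\begin{equation}
\label{fbi}
  \big|\KK\big(\xi\mapsto e^{-iL\zeta\cdot\xi-L|\xi-z|^2/2}\big)\big|
  \le Ce^{-cL}
\end{equation}
for all large $L$ and all $(z,\zeta)$ in a neighborhood of $(z_0,\zeta_0)$.
See \cite[Section 6]{Sj} and \cite[Section 9.6]{Hor}.

(b) Let $F$ be a closed subset of an open set $M\subset\R^d$. A covector
$\zeta\ne0$ is an {\it exterior normal} to $F$ at $z\in F$ if
$\zeta=d\phi(z)$ for a real $C^2$ function $\phi$ whose restriction to $F$ has
a local maximum at $z$. The microlocal form of Holmgren's theorem states that,
for $F=M\cap\supp\KK$, every exterior normal satisfies
$(z;\pm\zeta)\in\WF(\KK)$ with both signs \cite[Section 8.5]{Hor}.

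(c) Let $\Xi$ be a smooth vector field on $M$ such that $\zeta\cdot\Xi(z)=0$
for every $z\in F$ and every exterior normal $\zeta$ at $z$. Bony's theorem
states that any integral curve of $\Xi$ which meets $F$ is contained in $F$.
See \cite{Bony} and \cite[Section 8.5]{Hor}.
\medskip

\noindent
{\bf 2}. Let $H=H_0+V$ on $L^2(\R^3)$, where $V$ is real, continuous,
independent of time and $O(e^{-\alpha|x|})$.

(a) The operator $H$ has no positive eigenvalues and no singular continuous
spectrum. The operators $\Omega_\pm$ intertwine $H_0$ and $H$, and their range
is the orthogonal complement of the eigenfunctions. The negative spectral
subspace is finite-dimensional \cite[Sections XIII.3, XIII.8, XIII.13]{RS}.
Applying the last fact to $V-e^{-|x|}$ and using the min-max principle, we see
that the kernel of $H$ is finite-dimensional too.

(b) If $D$ is a measurable function with $|D(x)|\le Ce^{-\alpha|x|}$, then
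$D\,\one_{(-\infty,1)}(H)$ is trace class \cite[Section B.9]{Sim}.

\begin{thebibliography}{00}
\bibitem{Bony} Bony J.-M. Principe du maximum, in\'egalit\'e de Harnack et
  unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
  d\'eg\'en\'er\'es. Ann. Inst. Fourier 19 (1969), 277--304.
\bibitem{BHS} Borie A., Hadama S., Sabin J. Scattering for the positive
  density Hartree equation. arXiv:2504.19552.
\bibitem{BdB} Bruneau L., De Bi\`evre S. A Hamiltonian model for linear
  friction in a homogeneous medium. Comm. Math. Phys. 229 (2002), 511--542.
\bibitem{CMP} Caprino S., Marchioro C., Pulvirenti M. Approach to equilibrium
  in a microscopic model of friction. Comm. Math. Phys. 264 (2006), 167--189.
\bibitem{CdS} Collot C., de Suzzoni A.-S. Stability of steady states for
  Hartree and Schr\"odinger equations for infinitely many particles.
  arXiv:2007.00472.
\bibitem{CM} Cornean H.D., Marcelli G. On the self-consistent
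  Landauer--B\"uttiker formalism. arXiv:2309.01564.
\bibitem{EW} Enss V., Weder R. The geometrical approach to multidimensional
  inverse scattering. J. Math. Phys. 36 (1995), 3902--3921.
\bibitem{FT} Fermi E., Teller E. The capture of negative mesotrons in matter.
  Phys. Rev. 72 (1947), 399--408.
\bibitem{FLLS} Frank R.L., Lewin M., Lieb E.H., Seiringer R. A positive
  density analogue of the Lieb--Thirring inequality. Duke Math. J. 162 (2013),
  435--495.
\bibitem{FGS} Fr\"ohlich J., Gang Z., Soffer A. Friction in a model of
  Hamiltonian dynamics. Comm. Math. Phys. 315 (2012), 401--444.
\bibitem{Had} Hadama S. Asymptotic stability of a wide class of stationary
  solutions for the Hartree and Schr\"odinger equations for infinitely many
  particles. arXiv:2308.15929.
\bibitem{HT} Head-Gordon M., Tully J.C. Molecular dynamics with electronic
  frictions. J. Chem. Phys. 103 (1995), 10137--10145.
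\bibitem{Hor} H\"ormander L. The analysis of linear partial differential
  operators I. Second edition, Springer-Verlag, Berlin, 1990.
\bibitem{IS} Iagolnitzer D., Stapp H.P. Macroscopic causality and physical
  region analyticity in $S$-matrix theory. Comm. Math. Phys. 14 (1969),
  15--55.
\bibitem{JMPP} Jeblick M., Mitrouskas D., Petrat S., Pickl P. Free time
  evolution of a tracer particle coupled to a Fermi gas in the high-density
  limit. Comm. Math. Phys. 356 (2017), 143--187.
\bibitem{KSKG} Khosravi E., Stefanucci G., Kurth S., Gross E.K.U. Bound states
  in time-dependent quantum transport: oscillations and memory effects in
  current and density. Phys. Chem. Chem. Phys. 11 (2009), 4535--4538.
\bibitem{KSK} Komech A., Spohn H., Kunze M. Long-time asymptotics for a
  classical particle interacting with a scalar wave field. Comm. Partial Diff.
  Eq. 22 (1997), 307--335.
\bibitem{LS1} Lewin M., Sabin J. The Hartree equation for infinitely many
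  particles. I. Well-posedness theory. Comm. Math. Phys. 334 (2015), 117--170.
\bibitem{LS2} Lewin M., Sabin J. The Hartree equation for infinitely many
  particles. II. Dispersion and scattering in 2D. Anal. PDE 7 (2014),
  1339--1363.
\bibitem{RS} Reed M., Simon B. Methods of modern mathematical physics IV.
  Analysis of operators. Academic Press, New York, 1978.
\bibitem{Sim} Simon B. Schr\"odinger semigroups. Bull. Amer. Math. Soc. 7
  (1982), 447--526.
\bibitem{Sj} Sj\"ostrand J. Singularit\'es analytiques microlocales.
  Ast\'erisque 95 (1982).
\bibitem{Tre} Treschev D. Oscillator and thermostat. Discrete Contin. Dyn.
  Syst. 28 (2010), 1693--1712.
\end{thebibliography}

\end{document}
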